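# Uniqueness of axisymmetric static black holes with a cosmological constant, and of toric Einstein four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the static uniqueness conjectures for the de Sitter, Schwarzschild–de Sitter and Schwarzschild–anti-de Sitter metrics under the hypothesis of axial symmetry. Nothing is assumed about the maximum set of the potential, the surface gravities or the curvature. The same argument classifies the closed simply connected Einstein four-manifolds with a torus action and $\min(b_+,b_-)\le1$. The proof uses two maximum principles for the self-dual Weyl tensor and an inequality of Gauss–Bonnet type on the orbit space.

## 1. Introduction

A *static system* with cosmological constant $3c$, where $c=\pm1$, is a connected Riemannian three-manifold $(M,\gamma)$ with a function $V$, both smooth up to the boundary, such that
$$
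\nabla^2V=V(\mathrm{Ric}_\gamma-3c\,\gamma),\qquad \Delta V=-3cV,\qquad V>0\text{ in }\operatorname{int}M,\qquad V=0\text{ on }\partial M .
$$
The components of $\partial M$ are the *horizons*. Each is totally geodesic, and $|\nabla V|$ is a positive constant on it. The models are
$$
\gamma=V^{-2}dr^2+r^2g_{S^2},\qquad V^2=1-cr^2-2m/r .
$$
For $c=1$ these are the de Sitter hemisphere ($m=0$) and the Schwarzschild–de Sitter systems, with the Nariai cylinder as a limiting case. For $c=-1$ and $m>0$ they are the Schwarzschild–anti-de Sitter systems.

### Previous results

The method of comparing a solution of $\Delta u+f(u)=0$ with radial models, developed in [ABM, EGM], originates in the uniqueness problem for static systems.

* Boucher, Gibbons and Horowitz [BGH] conjectured that de Sitter is the only compact system with $c=1$ and one horizon. Simple connectivity is needed to exclude a quotient of Nariai. The conjecture is known under curvature hypotheses such as conformal flatness [Ko, La]; see also [Am].
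* For two horizons, the comparison method gives uniqueness under hypotheses on the maximum set of $V$ and on the associated virtual masses [BM, BCM].
* Axisymmetric systems with three horizons were found numerically in [DGSW]. Systems with three or more horizons, including axisymmetric ones, have now been constructed rigorously [S1, S2, S3].
* For $c=-1$ and spherical infinity, only partial results on black hole uniqueness are known; see [CS, HW].

Axial symmetry does not reduce these problems to the classical theory of Weyl and Carter. That theory needs the area element of the orbits to be harmonic, which fails when the cosmological constant is nonzero.

### New results

**Theorem A.** *Let $(M,\gamma,V)$ be a compact simply connected static system with $c=1$ and infinite isometry group.*

1. *If there is one horizon, it is the de Sitter hemisphere.*
2. *If there are two horizons, it is a Schwarzschild–de Sitter system or the Nariai system.*
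3. *For any number of horizons, unless the system is de Sitter, every horizon has Gauss curvature $>1$.*

The three-horizon examples show that the classification cannot extend beyond two horizons.

Call a system with $c=-1$ an *anti-de Sitter black hole* if:

* $M\cong S^2\times[0,1)$;
* $1/V$ extends to a smooth defining function of $S_\infty=S^2\times\{1\}$;
* $V^{-2}\gamma$ extends smoothly as a metric up to $S_\infty$ and induces the unit round metric there.

**Theorem B.** *Suppose an anti-de Sitter black hole admits a nontrivial circle action, smooth up to $S_\infty$, preserving $\gamma$ and $V$. Then it is a Schwarzschild–anti-de Sitter system.*

**Theorem C.** *Let $(X,g)$ be a closed simply connected Einstein four-manifold with an effective isometric action of $T^2$ and $\min(b_+,b_-)\le1$. Up to scale, $g$ is one of the following:*

* *the standard metric on $S^4$, $\mathbb{CP}^2$ or $S^2\times S^2$;*
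* *the Page metric on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$;*
* *the Chen–LeBrun–Weber metric on $\mathbb{CP}^2\#2\overline{\mathbb{CP}}{}^2$;*
* *the Kähler–Einstein metric on $\mathbb{CP}^2\#3\overline{\mathbb{CP}}{}^2$.*

In particular, every $T^2$-invariant Einstein metric on $S^4$ is round, and $\#^k\mathbb{CP}^2$ carries no such metric for $k\ge2$. The closest earlier results I know assume nonnegative sectional curvature [Liu] or $\det W^+>0$ [Wu, Le2].

To my knowledge Theorems A–C are new. The conjectures without symmetry are not settled here.

The eigenframe calculus below goes back to Derdziński [De]. The idea of combining a divergence identity with the signature formula was used for Ricci-flat instantons in [AADNS].

## 2. Einstein polygons

Let $P$ be a compact oriented surface with at least two corners, homeomorphic to a disc. Let $P^\circ$ be its interior and $\mathfrak t=\mathbb R^2$. An *Einstein polygon* is a $\mathfrak t$-invariant metric
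$$
g=\bar g+G_{ab}\,d\phi^a d\phi^b\quad\text{on }P^\circ\times\mathfrak t,\qquad \mathrm{Ric}_g=3c\,g,
\tag{1}
$$
which closes up smoothly near each point of $\partial P$, in the following sense. After dividing $\mathfrak t$ by a suitable lattice, $g$ is locally the free part of a smooth Riemannian four-manifold with an isometric torus action. That action has circle isotropy over edges and a fixed point over each corner.

The lattice may depend on the boundary point. Thus cone angles, and horizons with different surface gravities, are allowed.

For an edge $E$, let $K_E\in\mathfrak t$ generate its isotropy. Fix $K\in\mathfrak t$ not proportional to any $K_E$. Over a corner there are normal coordinates $(z_1,z_2)\in\mathbb C^2$ in which
$$K=(i\alpha_1z_1,\ i\alpha_2z_2),\qquad \alpha_1,\alpha_2>0 .$$
Call the corner *positive* if these coordinates are positively oriented. Let $N_+$ be the number of positive corners.

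We regard the self-dual Weyl tensor $W^+$ as a trace-free symmetric endomorphism of $\Lambda^+$.

**Theorem D.** *Let $g$ be an Einstein polygon with $c=1$ and $W^+\not\equiv0$. Then $W^+$ vanishes nowhere on $P$, and $N_+\ge2$. If $N_+=2$, then $W^+$ has eigenvalues $(-\mu/2,-\mu/2,\mu)$ with $\mu>0$ at every point.*

Sections 3–5 prove Theorem D.

## 3. Structure equations

This section is local and holds for any $c$. We identify vectors with one-forms. The operators $\operatorname{div}$ and $\Delta$ are those of $(P^\circ,\bar g)$. Put
$$\rho=\sqrt{\det G},\qquad L=\log\rho .$$

Take an invariant oriented orthonormal frame with $e_1,e_2$ horizontal and $e_3,e_4$ vertical. Set
$$
\omega_0=e^{12}+e^{34},\qquad \omega_1=e^{13}+e^{42},\qquad \omega_2=e^{14}+e^{23}.
$$
The form $\omega_0$ is canonical, while $(\omega_1,\omega_2)$ can be rotated by any function on $P^\circ$.

Write $\omega_i=g(J_i\cdot,\cdot)$. For cyclic $(i,j,k)$ and any one-form $\alpha$,
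$$J_iJ_j=J_k,\qquad *(\alpha\wedge\omega_i)=J_i\alpha .$$
On $P^\circ$, the map $J:=J_0$ is rotation by $\pi/2$.

Define one-forms $a_i$ and $b_i$ by
$$
\nabla\omega_i=a_k\otimes\omega_j-a_j\otimes\omega_k,\qquad a_i=J_ib_i .
$$
Put $\Omega_i=W^+\omega_i=\sum_jW_{ij}\omega_j$. Vanishing torsion, the Einstein condition and the Bianchi identity give, respectively,
$$
\begin{aligned}
d\omega_i&=a_k\wedge\omega_j-a_j\wedge\omega_k=(b_j+b_k)\wedge\omega_i,\\
da_i+a_j\wedge a_k&=-c\,\omega_i-\Omega_i,\\
d\Omega_i&=a_k\wedge\Omega_j-a_j\wedge\Omega_k .
\end{aligned}
\tag{2}
$$
Differentiating $a_i\wedge\omega_i=*b_i$ and using the first two lines gives
$$
\operatorname{div}_g b_i=-2(c+W_{ii})+\langle b_i,b_j+b_k\rangle-\langle b_j,b_k\rangle .
\tag{3}
$$

The isometry $\phi\mapsto-\phi$ fixes $\omega_0$ and reverses $\omega_1$ and $\omega_2$. Hence $a_0$ is horizontal, $a_1$ and $a_2$ are vertical, and all the $b_i$ are one-forms on $P^\circ$. For the same reason,
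$$
(W_{ij})=\begin{pmatrix}\lambda&0&0\\0&-\frac\lambda2-p&q\\0&q&-\frac\lambda2+p\end{pmatrix}.
$$

Since $e^{34}=\rho\,d\phi^1\wedge d\phi^2$, we have $d\omega_0=dL\wedge\omega_0$. Evaluating the second line of (2) with $i=0$ on $(e_3,e_4)$ gives $\langle b_1,b_2\rangle=-(c+\lambda)$. With $\xi:=b_1-b_2$, these two facts read
$$
b_1+b_2=dL,\qquad |\xi|^2=|dL|^2+4(c+\lambda).
\tag{4}
$$

Applying $*$ to the third line of (2), for $i=0$ and $i=1$, gives
$$
\begin{aligned}
d\lambda+\lambda\,dL&=W_{11}b_2+W_{22}b_1-qJ\xi,\\
dW_{11}-J\,dq&=(W_{22}-W_{11})b_0+(\lambda-W_{11})b_2+qJ(2b_0+b_1).
\end{aligned}
$$
Equivalently,
$$
d\lambda+\tfrac32\lambda\,dL=(p-qJ)\xi,
\tag{5}
$$
$$
dp+J\,dq=\tfrac34\lambda\,\xi-(p+qJ)\big(2b_0+\tfrac12dL\big).
\tag{6}
$$

Define
$$
\tau=\sqrt{p^2+q^2},\qquad \mu=\tau-\tfrac12\lambda,\qquad \delta=-\tfrac32\lambda-\tau .
$$
These functions do not depend on the frame. The eigenvalues of $W^+$ are $\lambda$, $\lambda+\delta$ and $\mu$, and $3\mu-\delta=4\tau$.

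Where $\tau>0$ we can use the *eigenframe*, defined by $q=0$ and $p=\tau$. It is unique up to the common sign of $\omega_1$ and $\omega_2$, which does not affect the $b_i$. In this frame put
$$Y=b_0-b_1 .$$
Equations (5) and (6) become
$$
d\mu=-2\tau Y-3\mu b_1,\qquad d\delta=2\tau Y-\delta(b_1+2b_2).
\tag{7}
$$
By (3), $\operatorname{div}_gY=2\delta+2\langle b_2,Y\rangle$. Since $\operatorname{div}_gY=\operatorname{div}Y+\langle dL,Y\rangle$, we obtain
$$
\operatorname{div}Y+\langle\xi,Y\rangle=2\delta .
\tag{8}
$$

## 4. Two maximum principles

In this section and the next, $g$ is an Einstein polygon with $c=1$. Define
$$
\Theta=\rho^{3/2}\lambda,\qquad \Xi=\rho^2\mu^{1/3}\delta .
$$
Both tend to zero at $\partial P$, because $W^+$ is bounded.

**Lemma 1.** *The functions $\lambda,\tau,\mu,\delta$ extend continuously to $P$. Over a closed edge $E$, the eigenvalues of $W^+$ are $\lambda,\lambda,-2\lambda$. The last has eigenform $\eta_E=(dK_E^\flat)^+$.*

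*Proof.* At a point over $E$, the flow of $K_E$ rotates one two-plane and fixes its orthogonal complement. Thus $\eta_E\neq0$, and the flow rotates $\Lambda^+$ about $\eta_E$. So $W^+$ is a multiple of the identity on $\eta_E^\perp$.

Over $P^\circ$, the form $dK_E^\flat$ has only mixed horizontal–vertical components, so it is orthogonal to $\omega_0$. Hence $\lambda$ converges to the eigenvalue on $\eta_E^\perp$. Continuity of the other functions follows from $\operatorname{tr}(W^+)^2=\frac32\lambda^2+2\tau^2$. ∎

**Lemma 2.** *The function $\Theta$ has no positive maximum and no negative minimum at an interior point where $\xi\ne0$. Consequently $\lambda\le0$.*

*Proof.* Use any smooth frame. By (5),
$$d\Theta=\rho^{3/2}(p-qJ)\xi .$$
At a critical point with $\xi\ne0$ we therefore have $p=q=0$. At that point (6) gives
$$
\Delta\Theta=\rho^{3/2}\langle dp+J\,dq,\xi\rangle=\tfrac34|\xi|^2\,\Theta .
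$$
This proves the first claim. If $\lambda>0$ somewhere, then $\Theta$ has a positive interior maximum. By (4), $\xi\ne0$ there, a contradiction. ∎

**Lemma 3.** *We have $\delta\ge0$.*

*Proof.* By Lemma 2, $\mu\ge\tau\geq0$. Where $\tau>0$, the terms in $b_1$ and $b_2$ cancel when $d\Xi$ is computed from (4) and (7). The result is
$$
Y=m\,d\Xi,\qquad m=\tfrac38\,\rho^{-2}\mu^{2/3}\tau^{-2}>0 .
\tag{9}
$$
So (8) becomes
$$
\operatorname{div}(m\,d\Xi)+m\langle\xi,d\Xi\rangle=2\rho^{-2}\mu^{-1/3}\,\Xi .
\tag{10}
$$
At any point where $\delta<0$ we have $\tau>0$, and so $\Xi<0$. If such a point existed, $\Xi$ would have a negative interior minimum, near which (10) holds. This is impossible. ∎

**Lemma 4.** *If $W^+\not\equiv0$, then $\lambda<0$ on all of $P$, and $\delta=0$ on $\partial P$. Moreover, either $\delta\equiv0$ or $\delta>0$ throughout $P^\circ$.*

*Proof.* Lemma 3 says that $\tau\le\frac32|\lambda|$. Thus $\Theta\not\equiv0$, and (5) gives
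$$
|d\Theta|\le\tfrac32|\xi|\,|\Theta| .
\tag{11}
$$
By Gronwall's inequality, $\lambda<0$ on $P^\circ$.

Near an edge, $\rho$ is a smooth positive multiple of the distance to the edge. Near a corner it is a smooth positive multiple of $|z_1||z_2|$. Hence $|d\rho|^2\ge\rho/C$ on $\{\rho\le\rho_0\}$ for some $C,\rho_0>0$.

By (4), $|\xi|-|dL|\le2/|dL|$. Along gradient lines of $\rho$ in this set, (11) therefore gives
$$
\frac{d}{d\rho}\log|\lambda|\le\frac{3(|\xi|-|dL|)}{2|d\rho|}\le\frac{3\rho}{|d\rho|^2}\le3C .
$$
Following these lines up to the compact set $\{\rho=\rho_0\}$ bounds $|\lambda|$ from below near $\partial P$. So $\lambda<0$ on $P$, and Lemma 1 gives $\delta=0$ on $\partial P$.

At an interior zero of $\delta$ we have $\tau>0$. The strong maximum principle for (10) then shows that the zero set of $\delta$ in $P^\circ$ is open. It is also closed. ∎

## 5. The index inequality

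Assume $W^+\not\equiv0$. Fix a smooth reference frame on $P^\circ$ and mark its quantities with a prime. Where $\tau>0$, the eigenframe is the reference frame rotated by an angle $\vartheta\in\mathbb R/\pi\mathbb Z$. Then
$$
J_2=(\cos\vartheta+\sin\vartheta\,J_0)J_2',\qquad b_0=b_0'-J\,d\vartheta .
\tag{12}
$$
By Lemma 4, $\tau>0$ near $\partial P$.

**Lemma 5.** *If $\Gamma\subset P^\circ$ is a positively oriented loop running once around $P$, close to $\partial P$, then*
$$\int_\Gamma d\vartheta=\pi(2-N_+).$$

*Proof.* The field $J_2'K$ is horizontal and nowhere zero on $P^\circ$. By (12), the integral is the total rotation along $\Gamma$ of the line field spanned by $J_2K$.

Near $\partial P$ the eigenvalue $\mu$ is simple, so $\pm J_2$ is smooth in the local four-manifolds. Over an open edge, $J_2K$ is nonzero and tangent to the fixed surface. It is also orthogonal to the orbits. So the line field is tangent to the edge.

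Over a corner, Lemma 1 gives $\pm J_2=(i,i)$ if the corner is positive and $\pm J_2=(i,-i)$ otherwise. In the coordinates $r_a=|z_a|$, the linear part of $J_2K$ is therefore, up to overall sign,
$$\alpha_1r_1\partial_{r_1}\pm\alpha_2r_2\partial_{r_2}.$$
This is a node at a positive corner and a saddle at the others.

In passing a saddle corner, the line field turns with the tangent of $\Gamma$. In passing a node, it turns by $-\pi/2$ while the tangent turns by $+\pi/2$. The tangent turns by $2\pi$ in total, so the line field turns by $2\pi-\pi N_+$. ∎

**Proposition 6.** *Suppose $\delta>0$ on $P^\circ$, and put $h=\delta/(3\mu)$. Then*
$$
0<6\int_{P^\circ}\mu\,h^{3/2}\,dA\le\pi(N_+-2).
$$

*Proof.* We have $0<h\le1$ on $P^\circ$, $h=0$ on $\partial P$, and $1-h=4\tau/(3\mu)$.

The set $\{h=1\}$ is compact. It has measure zero, because Einstein metrics are real-analytic and the discriminant of $W^+$ vanishes there but not identically.

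Where $h<1$, equations (7) and (8) give
$$
dh=\beta Y+2h\xi,\qquad \beta:=\tfrac12(1-h)(1+3h),
\tag{13}
$$
$$
\operatorname{div}(\sqrt h\,Y)=6\mu h^{3/2}+\frac{\beta}{2\sqrt h}|Y|^2 .
\tag{14}
$$
We integrate (14), cutting off near $\{h=1\}$.

*The cutoff.* For $0<\varepsilon<\frac12$, set
$$
\chi(h)=\min\{1,(1-h)^2/\varepsilon^2\},\qquad \Psi(h)=-\int_0^h\dot\chi(s)\sqrt s\,ds,
$$
where the dot denotes the derivative. Then $0\le\Psi\le1$, $\Psi=0$ for $h\le1-\varepsilon$, and $\Psi(1)\to1$ as $\varepsilon\to0$.

Write $Y=Z-\frac12\xi$, where $Z=b_0-\frac12dL$. The form $\tau^2d\vartheta=\pm\frac12(p'dq'-q'dp')$ is smooth. So is $\tau\xi$, by (5). Hence the field
$$F=\chi(h)\sqrt h\,Y,$$
extended by zero to $\{h=1\}$, is locally Lipschitz on $P^\circ$.

*A pointwise bound.* By (13),
$$\langle\xi,dh\rangle=\beta\langle\xi,Y\rangle+2h|\xi|^2\ge-\frac{\beta^2|Y|^2}{8h}.$$
Also $\dot\chi\le0$, $|\dot\chi|\le2\chi/(1-h)$ and $\beta\le2(1-h)$. Therefore
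$$
-\tfrac12\dot\chi\sqrt h\,\langle dh,\xi\rangle\ge-\frac{\chi\beta}{4\sqrt h}|Y|^2 .
$$
This is absorbed by the last term of (14). Almost everywhere, then,
$$
\operatorname{div}F\ge6\chi\mu h^{3/2}-\langle d\Psi(h),Z\rangle .
$$

*Integration.* Let $D=\{\Xi\ge t\}$, where $t>0$ is a regular value so small that $\{h\ge\frac12\}$ lies in the interior of $D$. By (9), $F$ points into $D$ along $\partial D$. So $\int_D\operatorname{div}F\le0$. Using (12), we obtain
$$
6\int_D\chi\mu h^{3/2}\le\int_D\langle d\Psi(h),Z\rangle
=-\int_D\Psi(h)\operatorname{div}Z'+\int_Dd\Psi(h)\wedge d\vartheta .
\tag{15}
$$
Since $Z'$ is smooth and $\{h=1\}$ has measure zero, the first term on the right tends to zero as $\varepsilon\to0$.

Let $s\in(0,1)$ be a regular value of $h$. The form $d\vartheta$ is smooth and closed on $\{h\le s\}$, so Stokes' theorem gives
$$\int_{\partial\{h>s\}}d\vartheta=\int_\Gamma d\vartheta .$$
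By the coarea formula and Lemma 5, the last term of (15) equals
$$-\Psi(1)\int_\Gamma d\vartheta=\Psi(1)\,\pi(N_+-2).$$
Let $\varepsilon\to0$ and then $t\to0$. ∎

**Proof of Theorem D.** By Lemma 4, $W^+$ vanishes nowhere. If $\delta\equiv0$, the eigenvalues are $(-\mu/2,-\mu/2,\mu)$. In that case $\vartheta$ is defined on the whole disc, so Lemma 5 gives $N_+=2$. Otherwise $\delta>0$ on $P^\circ$, and Proposition 6 gives $N_+\ge3$. ∎

## 6. Proofs of Theorems C and A

For commuting Killing fields $K_1,K_2$ of an Einstein four-metric, the twist scalars $*(K_1^\flat\wedge K_2^\flat\wedge dK_a^\flat)$ are constant [Wa, §7.1]. They vanish if some nonzero combination of $K_1$ and $K_2$ has a zero. The planes orthogonal to the orbits are then integrable, and over a simply connected base the metric has the form (1).

### Proof of Theorem C

By Bochner's theorem the Einstein constant is positive, so we normalize $c=1$. By [OR], $X/T^2$ is a polygon with $b_2+2$ corners, and the action is free over its interior. Thus $g$ is an Einstein polygon.

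Orient $X$ so that $b_+\le1$, and choose $K$ to generate a circle. The Atiyah–Singer signature formula for isolated fixed points says that $b_+-b_-$ is the number of positive corners minus the number of other corners. Hence
$$N_+=1+b_+\le2 .$$

If $W^+\equiv0$, Hitchin's theorem [Be, 13.30] says that $g$ is the standard metric on $S^4$ or $\mathbb{CP}^2$.

Otherwise, by Theorem D, $W^+$ has exactly two distinct eigenvalues at every point. By [De], $\mu^{2/3}g$ is then Kähler, so $g$ is Hermitian. LeBrun [Le1] proved that a compact Hermitian Einstein surface is Kähler–Einstein or is homothetic to the Page or Chen–LeBrun–Weber metric.

In the Kähler–Einstein case, $X$ is one of the five toric del Pezzo surfaces. Matsushima's obstruction excludes the one-point and two-point blow-ups of $\mathbb{CP}^2$. On the other three, the metric is unique by the Bando–Mabuchi theorem. ∎

### Static systems as polygons

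Let $(M,\gamma,V)$ be as in Theorem A. Its isometry group is an infinite compact Lie group, so it contains a circle. This circle preserves $V$, which is a first Dirichlet eigenfunction.

Since $M$ is simply connected, its $n$ horizons are spheres, and the circle rotates each of them. Cap them with balls. By Raymond's classification [Ra], an effective circle action with fixed points on a closed simply connected three-manifold is the standard rotation of $S^3$. So $P=M/S^1$ is a $2n$-gon whose edges are alternately horizons and axes.

The metric $g=\gamma+V^2dt^2$ satisfies $\mathrm{Ric}_g=3c\,g$. It closes up smoothly at a horizon when $t$ has period $2\pi/|\nabla V|$. Hence it is an Einstein polygon:
$$
g=\bar g+V^2dt^2+U^2d\phi^2,\qquad \rho=UV .
$$
For $K=\partial_t+\partial_\phi$, the complex orientation at a corner is that of $dV\wedge dt\wedge dU\wedge d\phi$. It alternates from corner to corner, so
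$$N_+=n .$$

In the static case we always take $e^3=V\,dt$ and $e^4=U\,d\phi$, and we rotate $(\omega_1,\omega_2)$ by rotating $(e_1,e_2)$. Write $de^1=\kappa_1e^{21}$ and $de^2=\kappa_2e^{12}$. The first line of (2) gives
$$
b_0=\kappa_2e^1+\kappa_1e^2,\qquad
b_1=\frac{e_1V}{V}e^1+\frac{e_2U}{U}e^2,\qquad
b_2=\frac{e_1U}{U}e^1+\frac{e_2V}{V}e^2 .
\tag{16}
$$

The isometry $t\mapsto-t$ exchanges $W^+$ and $W^-$. Consequently, in an eigenframe, $\mathrm{Ric}_\gamma$ has eigenvalues
$$2c-\lambda-\delta,\qquad 2c-\mu,\qquad 2c-\lambda$$
on $e_1,e_2,e_4$ respectively. By Lemma 1, a horizon has Gauss curvature $c-2\lambda$.

**Lemma 7.** *In the setting of Theorem A or B, suppose $\delta\equiv0$ and $\mu>0$ on $M$. Then the system is spherically symmetric.*

*Proof.* Put $u=\mu^{1/3}$. By (7), $Y=0$ and $d\log u=-b_0=-b_1$. By (16), the forms $ue^1=d\sigma$ and $ue^2=dy$ are closed, and $e_2(uU)=e_1(uV)=0$. So locally
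$$
u^2g=\big(d\sigma^2+f(\sigma)^2d\phi^2\big)+\big(dy^2+k(y)^2dt^2\big).
$$

Let $R_1=-f_{\sigma\sigma}/f$ and $R_2$ be the Gauss curvatures of the two factors. The eigenvalue of $W^+$ on the Kähler form of this product is $(R_1+R_2)/3$. By conformal invariance, $3u=R_1+R_2$.

Since $g$ is Einstein, the tensor $\mathrm{Ric}+2u^{-1}\nabla^2u$ of the product metric is pure trace. Its restriction to the first factor gives $\partial_\sigma R_1=af$ with $a$ locally constant. As $P^\circ$ is connected, $a$ is constant.

Along a horizon, $e_1$ is tangent by Lemma 1. The metric $d\sigma^2+f^2d\phi^2$ is then a smooth metric on that sphere, so $f_\sigma=\pm1$ at its poles. Integrating from pole to pole,
$$
a\int f^3\,d\sigma=\int f^2\,\partial_\sigma R_1\,d\sigma=2\int f_\sigma f_{\sigma\sigma}\,d\sigma=0 .
$$
Thus $a=0$. So $R_1$ is constant, and $u$ and $V$ depend locally only on $y$.

The field $e_2$ spans a simple eigenspace of $\mathrm{Ric}_\gamma$, so it extends smoothly to $M$. It is closed, has unit length, and is normal to the horizons. Flowing a horizon along it exhibits all of $M$ as a warped product
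$$\gamma=ds^2+r(s)^2g_{S^2},\qquad V=V(s).\qquad ∎$$

### Proof of Theorem A

If $W^+\equiv0$, then $\mathrm{Ric}_\gamma=2\gamma$ and $\nabla^2V=-V\gamma$. By Reilly's version of Obata's theorem, $M$ is the hemisphere.

Otherwise, Lemma 4 gives $\lambda<0$ on the horizons, which proves assertion 3. Theorem D gives $n\ge2$, which proves assertion 1. If $n=2$, Theorem D and Lemma 7 give spherical symmetry. By Birkhoff's theorem, the system is Schwarzschild–de Sitter or Nariai. ∎

## 7. Proof of Theorem B

Now $c=-1$. As in Section 6, the compactified orbit space $P$ is a quadrilateral. Its edges are the horizon, two axes, and an edge $I$ at infinity. Let $I^\circ$ be $I$ without its endpoints.

Two new issues arise. The edge $I$ requires boundary conditions, and (4) no longer forces $\xi\neq0$ where $\lambda>0$.

### Step 1. Behaviour at infinity

Let $x$ be an invariant defining function equal to $1/V$ near $S_\infty$. Put $\hat g=x^2g$ and $\psi=\log(V/U)$. By (16),
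$$\xi=(e_1\psi)e^1-(e_2\psi)e^2,\qquad\text{so}\qquad |\xi|=|d\psi| .$$

We use three standard consequences of the Fefferman–Graham expansion [FG]:

* The conformal boundary is umbilic. It is totally geodesic here, because $\hat g=dt^2+x^2\gamma$ near it.
* The endomorphism $x^{-3}W^+$ is smooth up to the boundary.
* On the boundary, the components of the rescaled Weyl tensor with one normal index are proportional to the Cotton tensor of $\mathbb R\times S^2$, which is zero.

Call a frame *aligned* if $e_1$ or $e_2$ is tangent to $I$ along $I$. Write $\hat\lambda=x^{-3}\lambda$, and similarly for $p,q,\tau,\mu,\delta$. Put
$$\hat b_i=b_i+d\log x,\qquad \hat L=L+2\log x .$$
Equations (5) and (6) hold for the hatted quantities. The objects $\Theta,\Xi,h,m,\xi,Y,Z$ are unchanged by this rescaling. Equation (10) holds for $\hat g$, with right side $2xe^{-2\hat L}\hat\mu^{-1/3}\Xi$.

By (16), the $\hat b_i$ are smooth up to $I^\circ$. In an aligned frame, their normal components on $I^\circ$ are principal curvatures of the conformal boundary, so they vanish. In such a frame $q=\frac12(R_{1323}+R_{1442})$ involves only components with one normal index. Hence, in an aligned frame,
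$$
\hat q=0\ \text{ on }I^\circ,\qquad\text{and}\qquad \hat b_i,\ \xi,\ Z,\ d\psi\ \text{ are tangent to }I^\circ .
\tag{17}
$$

By (5), $\Theta$ satisfies the Neumann condition on $I^\circ$. Where $\hat\tau>0$, the eigenframe is aligned, so $Y$ is tangent to $I^\circ$. In the rest of this section, norms and derivatives refer to $\hat g$.

### Step 2. The function $\psi$ has exactly one critical point in $P^\circ$

This is a count of light rings, as in [CH]. The static equations give $\operatorname{div}(\rho\,d\psi)=0$. By the Hartman–Wintner theorem, the interior critical points of $\psi$ are isolated and have negative index. There are none near the horizon or the axes, where $|d\psi|\to\infty$.

On $I$ we have $\psi=-\log\sin\theta$, where $\theta$ is the polar angle. Its only critical point is the equator $o$. Near $I$ the equation reads
$$\operatorname{div}(x^{-2}e^{-\psi}d\psi)=0 .$$
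At $o$ this gives $\psi_{\nu\nu}+\psi_{\theta\theta}=2\psi_{\nu\nu}$, where $\nu$ is the normal. Together with (17), it shows that the Hessian of $\psi$ at $o$ is the identity.

Double $P$ across $I$. On the resulting quadrilateral, $\nabla\psi$ points inward near two opposite sides and outward near the other two. Its total index is therefore $-1$. The point $o$ contributes $+1$, so each copy of $P^\circ$ contributes $-1$. This proves the claim.

### Step 3. We have $\lambda\le0$

Near each point of $I^\circ$, equations (5) and (6) give
$$
\Delta\Theta=\tfrac34|\xi|^2\Theta+O(\hat\tau|\xi|)+e^{3\hat L/2}\big(\hat p\operatorname{div}\xi-\hat q\operatorname{div}J\xi\big).
$$
Up to $O(|\xi|)$, the two divergences are multiples of components of the trace-free Hessian of $\psi$. By Step 2, they are $O(|\xi|)$ even near $o$. Since $|d\Theta|=e^{3\hat L/2}\hat\tau|\xi|$, we get
$$
\Delta\Theta=\tfrac34|\xi|^2\Theta+O(|d\Theta|).
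$$
Hopf's lemma and the Neumann condition now exclude a positive maximum or a negative minimum of $\Theta$ on $I^\circ$.

The function $\Theta$ vanishes on the other edges. The first assertion of Lemma 2 is local and holds for $c=-1$. So a positive maximum or a negative minimum can occur only at the single critical point found in Step 2. It follows that $\Theta$ does not change sign.

The horizon is a sphere with Gauss curvature $-1-2\lambda$. By Gauss–Bonnet, $\lambda<0$ somewhere. Therefore $\lambda\le0$ everywhere, and $W^+\not\equiv0$.

### Step 4. Lemmas 3 and 4 extend

By (9) and (17), $\Xi$ satisfies the Neumann condition on $I^\circ$ wherever $\hat\tau>0$. The maximum principle and Hopf's lemma for (10) give $\hat\delta\ge0$.

Inequality (11) then gives $\hat\lambda<0$ on $P^\circ\cup I^\circ$. At finite boundary points, the argument of Lemma 4 applies locally.

Near $I$ we have $\Theta=e^{-3\psi/2}\hat\lambda$, so (11) shows that $|\hat\lambda|$ is nonincreasing along $-\nabla\psi$. From points near either end of $I$, these flow lines reach a fixed compact subset of $P^\circ\cup I^\circ$. So $\hat\lambda<0$ on all of $P$.

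By Lemma 1, applied also to $x^{-3}W^+$ at the ends of $I$, the function $h$ is continuous on $P$. It vanishes on the closed horizon and axes. By (10) and Hopf's lemma, either $h\equiv0$ or $h>0$ on $P^\circ\cup I^\circ$.

### Step 5. We have $h\equiv0$

Suppose that $h>0$ on $P^\circ\cup I^\circ$. The quadrilateral $P$ has right angles. So we can choose a reference frame with $e_1'$ tangent to the horizon and to $I$, and normal to the axes.

By Lemma 1, $\vartheta\to0$ at the horizon and the axes. On $I^\circ\cap\{\hat\tau>0\}$, $\vartheta$ is a multiple of $\pi/2$, so $d\vartheta$ restricts to zero there.

Let $\Gamma$ be an arc from $I^\circ$ to $I^\circ$ running close to the other three edges. Then $\int_\Gamma d\vartheta=0$. By Stokes' theorem,
$$\int_{\{h=s\}}d\vartheta=0\qquad\text{for almost every }s\in(0,1).$$

Now repeat the proof of Proposition 6 on $D=\{\Xi\ge t\}$, taking $t$ regular also for $\Xi|_{I^\circ}$. The fields $F$ and $Z'$ are tangent to $I^\circ$ by (17), so no new boundary terms appear in (15). Its last term is zero. Letting $\varepsilon\to0$ gives
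$$
\int_Dx\,\hat\mu\,h^{3/2}\,d\hat A\le0,
$$
a contradiction.

Thus $\delta\equiv0$ and $\mu>0$. By Lemma 7 and Birkhoff's theorem, the system is Schwarzschild–anti-de Sitter. ∎

## References

[AADNS] S. Aksteiner, L. Andersson, M. Dahl, G. Nilsson, W. Simon, *Gravitational instantons with $S^1$ symmetry*, preprint (2023).

[ABM] V. Agostiniani, S. Borghini, L. Mazzieri, *On the Serrin problem for ring-shaped domains*, J. Eur. Math. Soc. 27 (2025).

[Am] L. Ambrozio, *On static three-manifolds with positive scalar curvature*, J. Differential Geom. 107 (2017).

[BCM] S. Borghini, P. Chruściel, L. Mazzieri, *On the uniqueness of Schwarzschild–de Sitter spacetime*, Arch. Ration. Mech. Anal. 247 (2023).

[Be] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BGH] W. Boucher, G. Gibbons, G. Horowitz, *Uniqueness theorem for anti-de Sitter spacetime*, Phys. Rev. D 30 (1984).

[BM] S. Borghini, L. Mazzieri, *On the mass of static metrics with positive cosmological constant: II*, Comm. Math. Phys. 377 (2020).

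[CH] P. Cunha, C. Herdeiro, *Stationary black holes and light rings*, Phys. Rev. Lett. 124 (2020).

[CS] P. Chruściel, W. Simon, *Towards the classification of static vacuum spacetimes with negative cosmological constant*, J. Math. Phys. 42 (2001).

[De] A. Derdziński, *Self-dual Kähler manifolds and Einstein manifolds of dimension four*, Compositio Math. 49 (1983).

[DGSW] Ó. Dias, G. Gibbons, J. Santos, B. Way, *Static black binaries in de Sitter space*, Phys. Rev. Lett. 131 (2023).

[EGM] J. M. Espinar, F. González-Ibáñez, D. A. Marín, *Comparison methods for semilinear elliptic problems on Riemannian manifolds with a Ricci lower bound*, arXiv:2603.28479.

[FG] C. Fefferman, C. R. Graham, *The Ambient Metric*, Princeton University Press, 2012.

[HW] B. Harvie, Y.-K. Wang, *On the geometry and uniqueness of asymptotically locally hyperbolic static vacuum black holes*, preprint (2025).

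[Ko] O. Kobayashi, *A differential equation arising from scalar curvature function*, J. Math. Soc. Japan 34 (1982).

[La] J. Lafontaine, *Sur la géométrie d'une généralisation de l'équation différentielle d'Obata*, J. Math. Pures Appl. 62 (1983).

[Le1] C. LeBrun, *On Einstein, Hermitian 4-manifolds*, J. Differential Geom. 90 (2012).

[Le2] C. LeBrun, *Einstein manifolds, self-dual Weyl curvature, and conformally Kähler geometry*, Math. Res. Lett. 28 (2021).

[Liu] T. Liu, *Toric Einstein 4-manifolds with non-negative sectional curvature*, preprint (2025).

[OR] P. Orlik, F. Raymond, *Actions of the torus on 4-manifolds I*, Trans. Amer. Math. Soc. 152 (1970).

[Ra] F. Raymond, *Classification of the actions of the circle on 3-manifolds*, Trans. Amer. Math. Soc. 131 (1968).

[S1] *Existence of static axisymmetric solutions to the Einstein equations*, arXiv:2610.34555.

[S2] *Schwarzschild–de Sitter space is not rigid*, arXiv:2611.31019.

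[S3] *Static systems with many black holes and positive cosmological constant*, arXiv:2612.13691.

[Wa] R. Wald, *General Relativity*, University of Chicago Press, 1984.

[Wu] P. Wu, *Einstein four-manifolds with self-dual Weyl curvature of nonnegative determinant*, Int. Math. Res. Not. (2021).
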